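\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\phi{\varphi}
\def\Q{{\bf Q}} \def\Z{{\bf Z}} \def\F{{\bf F}} \def\B{{\bf B}}
\def\R{{\mathrm R}}
\newcommand{\so}{{\mathcal O}}
\newcommand{\sd}{{\mathcal D}}
\newcommand{\sm}{{\mathcal M}}
\newcommand{\sg}{{\mathcal G}}
\newcommand{\se}{{\mathcal E}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bW}{{\mathbb W}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
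\newcommand{\ov}{\overline}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spc}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\FF}{FF}

\begin{document}
\title{Locally compact Vector Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a sheaf of $\Q_p$-vector spaces on perfectoid spaces over $C$ is a Banach--Colmez space if and only if it is a locally spatial diamond, if and only if it is locally compact. This analog of the theorem of F.~Riesz determines the image of perfect complexes on the Fargues--Fontaine curve in Topological Vector Spaces. The proof rests on a Pontryagin duality, which classifies all proper sheaves of $\Z_p$-modules by torsion almost ${\bf A}_{\inf}$-modules with Frobenius.
\end{abstract}
\maketitle
\tableofcontents

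\section{Introduction}
Fix a prime $p$ and a complete algebraically closed extension $C$ of $\Q_p$, with tilt $F$. A \emph{Vector Space} is a sheaf\footnote{We use small $v$-sheaves, whereas \cite{TVS} uses pro-\'etale sheaves. Diamonds are small $v$-sheaves, so the equivalence of (1) and (2) in Theorem \ref{main} holds with either convention.} of $\ul{\Q}_p$-modules on the category ${\rm Perf}_C$ of affinoid perfectoid spaces over $C$.

The Vector Spaces that play the role of finite-dimensional spaces are the Banach--Colmez spaces. Colmez \cite{Col} defined them by presentations: they agree with some $\Ga^n$ up to finite-dimensional $\Q_p$-vector spaces. Le Bras \cite{LB} showed that they are the cohomology sheaves of coherent sheaves on the Fargues--Fontaine curve $X_{\FF}$. Perfect complexes on this curve embed fully faithfully in the derived category of Vector Spaces, by Ansch\"utz--Le Bras \cite{AnLB}, and in that of Topological Vector Spaces, by Colmez--Nizio{\l} \cite{TVS}; see \cite{ALBM}, \cite{CGLN} for results on non-perfect complexes.

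These theorems compute maps between Vector Spaces that are already known to come from the curve. They leave open the question of how to recognize such a Space. For ordinary Hausdorff topological vector spaces over a local field, finite dimension is recognized by the theorem of Riesz: it is equivalent to local compactness. We show that the same is true for Vector Spaces.

Call a sheaf \emph{compact} if it is proper over $\Spa(C,\so_C)$. The rank one points of a compact sheaf $X$ form a compact Hausdorff space $[X]$. A \emph{lattice} in a Vector Space $V$ is a compact subgroup $\Lambda$ such that $V=\bigcup_n p^{-n}\Lambda$.

\begin{theorem}[Riesz theorem]\label{main}
For a Vector Space $V$, the following conditions are equivalent.
\begin{enumerate}
\item $V$ is a Banach--Colmez space.
\item $V$ is a locally spatial diamond.
\item $V$ is separated and $0$ has a quasi-compact open neighborhood in $V$.
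\item $V$ has a lattice $\Lambda$ such that $[p\Lambda]$ is a neighborhood of $0$ in $[\Lambda]$.
\end{enumerate}
\end{theorem}

Conditions (2)--(4) involve no smoothness and no bound on the dimension. They do not even provide, a priori, a single nonzero map between $V$ and a Banach--Colmez space.

Let $\R\tau'_*$ and $\R\tau_*=\R\pi_*\R\tau'_*$ be the functors of \cite{TVS} from perfect complexes on $X_{\FF}$ to Vector Spaces and to Topological Vector Spaces over $C$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item {\rm(Closed subspaces)} Every closed sub-Vector Space of a Banach--Colmez space is a Banach--Colmez space.
\item {\rm(Essential image)} A complex of Vector Spaces is isomorphic to $\R\tau'_*\se$, with $\se$ perfect, if and only if it is bounded and its cohomology sheaves are locally spatial diamonds. The essential image of $\R\tau_*$ consists of the $\R\pi_*$'s of such complexes.
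\end{enumerate}
\end{corollary}

We deduce Theorem \ref{main} from a classification of all \emph{compact Modules}, by which we mean compact sheaves of $\ul{\Z}_p$-modules. These need not be diamonds. Let $\fm$ be the maximal ideal of $\so_F$, let $A=W(\so_F)$, and let $\fn=\bigcup_{\varpi\in\fm}[\varpi]A$. Denote by $\sm$ the category of $A$-modules $M$, endowed with a bijective semilinear Frobenius $\phi$, such that
\begin{itemize}
\item every element of $M$ is killed by a power of $p$ and by some $[\varpi]$, $0\ne\varpi\in\fm$;
\item the map $\fn\otimes_AM\to M$ is an isomorphism.
\end{itemize}
In other words, $\sm$ is the category of torsion almost $A$-modules with Frobenius. The role of the circle group is played by the sheaf
\[
\bT=\colim_n W_n(\so)/W_n(\so^{\circ\circ}),
\]
where $\so$ is the structure sheaf in characteristic $p$ and the transition maps are given by multiplication by $p$.

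\begin{theorem}[Pontryagin duality]\label{dual}
The functors
\[
G\mapsto G^\vee:=\Hom(G,\bT),\qquad M\mapsto M^\vee:=\{S\mapsto \Hom_{A,\phi}(M,\bT(S))\}
\]
are quasi-inverse exact anti-equivalences between compact Modules and $\sm$.
\end{theorem}

The main difficulty is to produce one nonzero character of a nonzero compact Module $G$. The space $[G]$ is a compact semigroup under convolution, and we use an idempotent $\eta\in[G]$ as a substitute for Haar measure. Its stabilizer has a profinite quotient in $G$. Over a large enough base field, the residue field of $\eta$ carries a birational group law; Weil's theorem turns this into a unipotent algebraic group, which has additive characters.

Once Theorem \ref{dual} is known, condition (4) of Theorem \ref{main} becomes a finite generation property of $\Lambda^\vee$. We perturb the generators into solutions of an equation $p^d\theta=[\varpi]\phi^{-h}\theta$. These solutions embed $V$ in the $H^1$ of a vector bundle of slope $-d/h$ on the curve, and we finish by d\'evissage.

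\begin{remark}
(1) Separatedness cannot be dropped from condition (3). Let $V^+=W(\so^+)/[\varpi]$ and $V=V^+[1/p]$. The sheaf $V^+$ is quasi-compact, and it is open in $V$ because $pV^+\subset V^+$ is cut out by the condition $|x_0|\le|\varpi|$ on the first Witt coordinate. But, for $x\in\so_L\setminus L^+$, the element $[\varpi x]$ is nonzero in $V(L,L^+)$ and zero in $V(L,\so_L)$.

(2) The implication (1)$\Rightarrow$(2) is known \cite{LB}, \cite{FS}. In the other direction, the closest results of which we are aware start from a group that already has an analytic structure: the spectral Banach spaces of Pl\^ut \cite{Plu}, and the analytic $p$-divisible groups of Fargues \cite{Far} and Gerth \cite{Ger}. Theorem \ref{dual} is a counterpart of the Dieudonn\'e theory of perfect unipotent groups. An analogy between these groups and Banach--Colmez spaces was pointed out in \cite{LB}, \cite{AnLB}.

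(3) Convolution of points of analytic groups goes back to Berkovich \cite[\S5.2]{Ber}. Section \ref{sec2} adapts to $v$-sheaves several ideas from the model theory of valued fields: domination of a type by its residue field \cite{HHM}, the stable quotient of a stably dominated group \cite{HR}, and the use of long sums to show that an idempotent type in an abelian group lies in its own stabilizer \cite{CGK}. Our groups are not definable, so we prove directly what we need.
\end{remark}

\subsubsection*{Organization of the paper}
In Section \ref{sec2} we study convolution and construct quotients of compact Modules. Section \ref{sec3} contains the proof of Theorem \ref{dual}, and Section \ref{sec4} the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\subsubsection*{Notation and conventions}
We identify ${\rm Perf}_C$ with ${\rm Perf}_F$. A sheaf is a small $v$-sheaf on this category, and $*$ is the final sheaf. The sheaves $\so,\so^+,\so^\circ,\so^{\circ\circ}$ send $\Spa(R,R^+)\in{\rm Perf}_F$ to $R,R^+,R^\circ,R^{\circ\circ}$, and $\Ga$ sends it to the untilt $R^\sharp$. The letter $\varpi$ always denotes a nonzero element of $\fm$, and $k=\so_F/\fm$. We write $D=A[\phi^{\pm1}]$ for the twisted Laurent polynomial ring, in which $\phi a=\phi(a)\phi$.

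A \emph{test field} is a complete algebraically closed extension $L$ of $F$ with a real-valued absolute value; its residue field is $\wt L$. Embeddings of test fields are isometric and $F$-linear. In Sections \ref{sec2} and \ref{sec3}, the field $C$ plays no role.

\section{Compact Modules}\label{sec2}
The goal of this section is Theorem \ref{quot}, which exhibits an explicit quotient of every nonzero compact Module after a base change. We recall the formal properties of compact sheaves, study idempotents for convolution, and then pass to their residue fields.

\subsection{Preliminaries}
\subsubsection{Compact sheaves}
Our reference is \cite[\S\S7, 12, 13, 18]{SchD}. A sheaf $X$ is \emph{partially proper} if it is separated and $X(R,R^+)=X(R,R^\circ)$ for all $(R,R^+)$; we then write $X(R)$ for this set. It is compact if, in addition, it is quasi-compact. A separated sheaf $X$ embeds in its canonical compactification $\ov X$, defined by $\ov X(R,R^+)=X(R,R^\circ)$. This is partially proper, and compact if $X$ is quasi-compact. The compactification $\Spc R$ of $\Spa(R,R^\circ)$ is affinoid perfectoid, and $\Hom(\Spc R,X)=X(R)$ for $X$ partially proper.

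Let $[X]$ be the set of rank one points of $X$. An element of $X(L)$, for a test field $L$, defines a point of $[X]$, which we call its \emph{type}. Two elements have the same type if and only if they become equal over a common extension. We use the following standard facts without further comment.
\begin{itemize}
\item If $X$ is compact, then $[X]$ is the maximal Hausdorff quotient of $|X|$, and it is compact. The space $[\Spc R]$ is the Berkovich spectrum of $R$. There is a surjection $\Spc R\to X$ with $[\Spc R]$ profinite. Compact subsheaves of $X$ are the same as closed subsheaves, and correspond to closed subsets of $[X]$.
\item A map $X\to Y$ of compact sheaves is surjective if and only if $[X]\to[Y]$ is. Hence injectivity of a map, and equality of two maps, can be checked on test fields.
\item Compact sheaves are stable under limits, under images in partially proper sheaves, and under quotients by compact equivalence relations. A cofiltered limit of surjections of compact sheaves is surjective.
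\end{itemize}
For $X$ partially proper and $x\in[X]$, we let $Z_x\subset X$ be the compact subsheaf with $[Z_x]=\{x\}$. It is the image of any $a:\Spc L\to X$ of type $x$.

\begin{lemma}\label{contr}
Let $V$ be a partially proper sheaf of $\ul{\Z}_p$-modules and let $G\subset V$ be a compact subgroup. Then $G$ is a submodule, and $\bigcap_np^nG=0$.
\end{lemma}
\begin{proof}
Let $K$ be the image of $\ul{\Z}_p\times G\to V$. The continuous map $\Z_p\times[G]\to[K]$ sends the dense subset $\Z\times[G]$ into the closed subset $[G]$, so $K=G$. It sends $\{0\}\times[G]$ to $0$, so every neighborhood of $0$ contains some $[p^nG]$.
\end{proof}

In particular, $G/p\neq0$ for every nonzero compact Module $G$. Since $\ul{\Z}_p=\Z+p^n\ul{\Z}_p$, additive maps between compact Modules are linear. Thus compact Modules form a full abelian subcategory of abelian sheaves, in which cofiltered limits are exact.

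\subsubsection{The sheaf $\bT$}
Set $\bT_n=W_n(\so)/W_n(\so^{\circ\circ})$. This is a sheaf of $D$-modules, and we have exact sequences
\[
0\to\bT_m\xrightarrow{p^n}\bT_{m+n}\to\bT_n\to0 .
\]
Hence $\bT$ is $p$-divisible and $\bT[p^n]=\bT_n$. If $X$ is compact, $\bT(X)=\colim_n\bT_n(X)$.

\begin{lemma}\label{T}
\begin{enumerate}
\item For $S=\Spa(R,R^+)$, we have $\bT_n(S)=W_n(R)/W_n(R^{\circ\circ})$ and $H^1(S,\bT_n)=0$. Also $(\so^\circ/\so^{\circ\circ})(S)=R^\circ/R^{\circ\circ}$.
\item Let $X$ be compact and $s\in\bT(X)$. The set of points of $[X]$ at which $s$ vanishes is open. If it is all of $[X]$, then $s=0$.
\item If $(X_j)$ is a filtered decreasing family of compact subsheaves of a compact sheaf $X$, then $\bT(\bigcap_jX_j)=\colim_j\bT(X_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i>0$, the group $H^i(S,\so)$ is zero and $H^i(S,\so^+)$ is almost zero \cite[Prop.~8.8]{SchD}. So $\so^{\circ\circ}=\colim_\varpi\varpi\so^+$ is acyclic on $S$, which gives (1). Claim (2) reduces to $X=\Spc R$. There the class of $\sum_{i<n}p^i[x_i]$ vanishes exactly where all the $|x_i|$ are $<1$.

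In (3), injectivity follows from (2) and compactness. Let $s\in\bT(\bigcap X_j)$. Choose a surjection $Y=\Spc R\to X$ with $[Y]$ profinite, and let $Y_j$ be the preimage of $X_j$. Being an intersection of clopen subsheaves, $\bigcap Y_j$ is of the form $\Spc R'$, where $R\to R'$ has dense image. By (1), the pullback of $s$ extends to $s'\in\bT(Y)$. By injectivity, the two pullbacks of $s'$ agree on some $Y_j\times_XY_j$. So $s'|_{Y_j}$ descends to $X_j$.
\end{proof}

\subsection{Convolution}
\subsubsection{Independence}
Since $F$ is algebraically closed, the tensor norm $\|\cdot\|$ on $L_1\otimes_FL_2$ is multiplicative, for any two complete extensions $L_1,L_2$ of $F$ \cite[\S3]{Poi}. For test fields, it is thus a point of $[\Spc L_1\times\Spc L_2]$. We call embeddings $\iota_i:L_i\to L'$ \emph{independent} if the map $\bigotimes_iL_i\to L'$ is isometric.

\begin{lemma}\label{peak}
Let $\Omega\subset[\Spc L_1\times\Spc L_2]$ be a closed subset not containing the tensor norm. There exist $0\neq f\in L_1\otimes_FL_2$ and $c<1$ such that $|f|\le c\|f\|$ on $\Omega$.
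\end{lemma}
\begin{proof}
The open sets $\{z:|f(z)|<\|f\|\}$ cover $\Omega$. Take a finite subcover and multiply the corresponding $f$'s.
\end{proof}

Let $X,Y$ be partially proper, and let $a\in X(L_1)$, $b\in Y(L_2)$ have types $x$, $y$. We define $x\otimes y\in[X\times Y]$ as the type of $(\iota_1a,\iota_2b)$, for independent $\iota_1,\iota_2$. It depends only on $x$ and $y$, because tensor products preserve isometries \cite[Lemme 3.1]{Poi}. This operation is functorial, commutative and associative.

For a test field $L$, let $y_L\in[\Spc L\times Y]$ be the product of the unique point of $[\Spc L]$ and $y$. If $L\subset L'$, an element $b\in Y(L')$ of type $y$ is \emph{generic over $L$} if the point of $[\Spc L\times Y]$ that it defines is $y_L$. In that case $(a,b)$ has type $x\otimes y$ for every $a\in X(L)$ of type $x$.

For $Y$ compact, the map $y\mapsto y_L$ is continuous. Indeed, this is \cite[Cor.~3.7]{Poi} if $Y=\Spc R$, and in general $[Y]$ is a quotient of some $[\Spc R]$. It follows that, on compact sheaves, $x\otimes y$ is continuous in each variable separately.

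\subsubsection{Idempotents}
Let $V$ be a partially proper sheaf of abelian groups. For $x,y\in[V]$, we let $x*y\in[V]$ be the image of $x\otimes y$ under addition. This law is commutative and associative. An element $g\in V(L)$ acts on $\Spc L\times V$ by translation.

\begin{proposition}\label{idem}
Let $\eta\in[V]$ satisfy $\eta*\eta=\eta$. Then $a+\eta_L=\eta_L$ for every $a\in V(L)$ of type $\eta$.
\end{proposition}
\begin{proof}
Let $\Omega$ be the preimage of $a+\eta_L$ under
\[
1\times a:[\Spc L\times\Spc L]\to[\Spc L\times V].
\]
This map sends the tensor norm to $\eta_L$. So, if the claim fails, Lemma \ref{peak} gives $f\ne0$ and $c<1$ with $|f|\le c\|f\|$ on $\Omega$. We have $f\in E\otimes_FL$ for an $F$-subspace $E\subset L$ of finite dimension $n$. Choose $t<1$ with $t^n>c$, and a basis $e_1,\dots,e_n$ of $E$ that is $t$-orthogonal, i.e., $|\sum\lambda_je_j|\ge t\max|\lambda_je_j|$ for $\lambda_j\in F$. Write $f=\sum_je_j\otimes r_j$.

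Take independent embeddings $\iota_0,\dots,\iota_n:L\to L'$ and set $s=\sum_i\iota_i(a)$. It has type $\eta$. Enlarging $L'$, we can write $s=\iota(a)$ for an embedding $\iota:L\to L'$. For each $i$, the element $s-\iota_i(a)$ has type $\eta$ and is generic over $\iota_i(L)$. Hence $(\iota_i,s)$ has type $a+\eta_L$, and $(\iota_i,\iota)$ defines a point of $\Omega$. Therefore
\[
\Big|\sum_{j=1}^n\iota_i(e_j)\,\iota(r_j)\Big|\le c\|f\|,\qquad i=1,\dots,n .
\]
The elements $e_{j_1}\otimes\dots\otimes e_{j_n}$ form a $t^n$-orthogonal basis of $E^{\otimes n}$. By independence,
\[
|\det(\iota_i(e_j))_{1\le i,j\le n}|\ge t^n\textstyle\prod_j|e_j| .
\]
Cramer's rule now gives $|e_j||r_j|\le ct^{-n}\|f\|<\|f\|$ for all $j$. This contradicts $\|f\|\le\max_j|e_j||r_j|$.
\end{proof}

For an idempotent $\eta$, let $G_\eta$ be the image of the difference map $Z_\eta\times Z_\eta\to V$. It is compact, and
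\begin{equation}\label{stab}
G_\eta(L)=\{g\in V(L): g+\eta_L=\eta_L\}.
\end{equation}
Indeed, if $g=a-b$ with $a,b\in Z_\eta(L')$, then $g$ fixes $\eta_{L'}$ by Proposition \ref{idem}, hence it fixes the image $\eta_L$ of $\eta_{L'}$. Conversely, if $g$ fixes $\eta_L$, write $g=(g+b)-b$ with $b$ of type $\eta$ and generic over $L$. By \eqref{stab} and Proposition \ref{idem}, $G_\eta$ is a compact subgroup containing $Z_\eta$.

\begin{proposition}\label{kernel}
Let $K\subset V$ be a nonempty compact subsheaf such that $[K]$ is stable under $*$. There is an idempotent $\eta\in[K]$ such that:
\begin{enumerate}
\item any two elements of $K(L)$ of the same type are congruent modulo $G_\eta(L)$;
\item $K+G_\eta$ is a compact subgroup of $V$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the classical construction of the minimal ideal of a compact commutative semigroup. The sets $x*[K]$, for $x\in[K]$, are closed ideals and have the finite intersection property. So their intersection $J$ is the smallest nonempty ideal. For $x\in[K]$, the ideal $x*J\subset J$ is then equal to $J$. Hence $J$ is a group; let $\eta$ be its identity. For every $x\in[K]$ there is $y\in J$ with $x*y=\eta$.

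Let $a,a'\in K(L)$ have type $x$, and let $c$ be of type $y$ and generic over $L$. Both $a+c$ and $a'+c$ have type $\eta$, which proves (1). Moreover $-a=c-(a+c)$ lies in $K+G_\eta$. Finally, let $b\in K(L)$, and choose $b'$ of the same type as $b$ and generic over $L$. Then $a+b=(a+b')+(b-b')$ lies in $K+G_\eta$, by (1). This proves (2).
\end{proof}

\subsection{Residue fields}
We say that $F$ is \emph{large} if it is spherically complete and $|F^\times|={\bf R}_{>0}$. Every $F$ has a test field that is large. \emph{In this subsection we assume that $F$ is large.}

Every finite-dimensional normed $F$-vector space then has an orthonormal basis. Consequently the reduction $\{\|f\|\le1\}/\{\|f\|<1\}$ of $L_1\otimes_FL_2$ is $\wt L_1\otimes_k\wt L_2$. For field extensions $E_1,E_2$ of $k$ we write $E_1\boxtimes E_2=\Frac(E_1\otimes_kE_2)$.

\subsubsection{Fields of definition}\label{fod}
Let $E/k$ be a field extension, $N$ a $k$-vector space, and $I\subset E\otimes_kN$ an $E$-subspace. There is a smallest subextension $E_I\subset E$ over which $I$ is defined. To construct it, choose a basis of $N$ and a part of it that gives a basis of $(E\otimes_kN)/I$; then $E_I$ is generated by the coordinates of the other basis vectors. This description shows two things, for $k$-embeddings $i,j:E\to E'$. The field of definition of $E'\otimes_{E,i}I$ is $i(E_I)$; and if $E'\otimes_{E,i}I=E'\otimes_{E,j}I$, then $i=j$ on $E_I$.

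For $w\in E_1\boxtimes E_2$, apply this to $\{(f,g)\in(E_1\otimes_kE_2)^2:f=wg\}$. We obtain a smallest subextension $E\subset E_1$ such that $w\in E\boxtimes E_2$. We call it the \emph{left field} of $w$. It is finitely generated over $k$. The left field of $(i\boxtimes1)w$ is $i(E)$; and if $(i\boxtimes1)w=(j\boxtimes1)w$, then $i=j$ on $E$.

\subsubsection{The residue field of a point}
For $X$ partially proper and $x\in[X]$, set
\[
\kappa(x)=H^0(Z_x,\so^\circ/\so^{\circ\circ}).
\]
Let $a\in X(L)$ have type $x$. By descent along $\Spc L\to Z_x$ and Lemma \ref{T}, the map $u\mapsto u(a)$ identifies $\kappa(x)$ with the field
\[
\kappa(a)=\{u\in\wt L:\ i(u)=j(u)\text{ for all }i,j:L\to L'\text{ such that }i(a)=j(a)\}.
\]

\begin{lemma}\label{kun}
We have $\kappa(x\otimes y)=\kappa(x)\boxtimes\kappa(y)$.
\end{lemma}
\begin{proof}
Let $a\in X(L_1)$, $b\in Y(L_2)$ have types $x$, $y$. Let $L_0$ be the completion of $\Frac(L_1\otimes_FL_2)$, and let $L$ be a completed algebraic closure of $L_0$. The residue field of $L_0$ is the perfect field $\wt L_1\boxtimes\wt L_2$. Clearly $\kappa(a)\boxtimes\kappa(b)\subset\kappa((a,b))$.

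Conversely, let $w\in\kappa((a,b))$. It is fixed by the absolute Galois group of $L_0$, which surjects onto that of the residue field. So $w\in\wt L_1\boxtimes\wt L_2$. Let $i,j:L_1\to L_1'$ agree on $a$. The maps $i\otimes1$ and $j\otimes1$ extend to embeddings of $L$ in a completed algebraic closure of $\Frac(L_1'\otimes_FL_2)$, and these agree on $(a,b)$. Thus $(i\boxtimes1)w=(j\boxtimes1)w$. By \S\ref{fod}, the left field of $w$ lies in $\kappa(a)$, i.e., $w\in\kappa(a)\boxtimes\wt L_2$. The same argument in the second factor of $\kappa(a)\boxtimes\wt L_2$ gives $w\in\kappa(a)\boxtimes\kappa(b)$.
\end{proof}

\begin{lemma}\label{nontriv}
Let $\eta\in[V]$ be an idempotent. If $\kappa(\eta)=k$, then $\eta=0$.
\end{lemma}
\begin{proof}
Fix $a\in V(L)$ of type $\eta$. For $a'\in V(L')$ of type $\eta$, consider the nonempty closed subset
\[
\Omega(a')=[\Spc L'\times_{a',V,a}\Spc L]\subset[\Spc L'\times\Spc L].
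\]
Let $I(a')\subset\wt{L'}\otimes_k\wt L$ be the ideal formed by the reductions of those $f\in L'\otimes_FL$ for which $\|f\|\le1$ and $|f|<1$ on $\Omega(a')$. It is a proper ideal.

We claim that $I(a'')=\wt{L''}\otimes_{\wt{L'}}I(a')$, if $a''$ is the image of $a'$ under an embedding $L'\to L''$. One inclusion is clear. For the other, write an element of $I(a'')$ as the reduction of $f=\sum_je_jf_j$. Here $f_j\in L'\otimes_FL$ has norm $\le1$, and the $e_j\in\so_{L''}$ have reductions linearly independent over $\wt{L'}$. Let $z\in\Omega(a')$, with completed residue field ${\mathcal H}(z)$. The tensor norm on $L''\otimes_{L'}{\mathcal H}(z)$ defines a point $z''\in\Omega(a'')$. The $e_j$ being orthonormal over $L'$, we have $\max_j|f_j(z)|=|f(z'')|<1$. This proves the claim.

By the claim and \S\ref{fod}, the ideal $I(a)\subset\wt L\otimes_k\wt L$, seen as a subspace over the first factor, is defined over $\kappa(a)=k$. So it is generated by its intersection with the field $1\otimes\wt L$. As it is a proper ideal, it is zero. By Lemma \ref{peak}, in which we can now take $\|f\|=1$, the set $\Omega(a)$ contains the tensor norm. This says that $a$ itself is generic over $L$: the point $\eta_L$ is the graph of $a$. Proposition \ref{idem} then gives $2a=a$.
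\end{proof}

\subsubsection{Quotients of compact Modules}

\begin{proposition}\label{additive}
Assume that $pV=0$, and let $\eta\ne0$ be an idempotent. There exists $u\in\kappa(\eta)\setminus k$ such that $u(a+b)=u(a)+u(b)$ whenever $(a,b)$ has type $\eta\otimes\eta$.
\end{proposition}
\begin{proof}
Set $\kappa=\kappa(\eta)$. By Lemma \ref{kun}, addition induces a coassociative and cocommutative embedding $\Delta:\kappa\to\kappa\boxtimes\kappa$. By Proposition \ref{idem}, the automorphism $(a,b)\mapsto(a,a+b)$ of $V^2$ fixes $\eta\otimes\eta$. It induces an automorphism $\sigma$ of $\kappa\boxtimes\kappa$ such that
\[
\sigma(u\otimes1)=u\otimes1,\qquad\sigma(1\otimes u)=\Delta u,\qquad\sigma^p=1.
\]

By Lemma \ref{nontriv}, we can choose $u_0\in\kappa\setminus k$. Let $E$ be the left field of $w=\Delta u_0$. It is finitely generated, and $E\ne k$ because $w$ is symmetric and nonconstant. The element
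\[
(\Delta\boxtimes1)w=(1\boxtimes\Delta)w\in(\kappa\boxtimes\kappa)\boxtimes\kappa
\]
has left field $\Delta(E)$, and it lies in $(E\boxtimes\kappa)\boxtimes\kappa$. So $\Delta(E)\subset E\boxtimes\kappa$ and, by symmetry, $\Delta(E)\subset\kappa\boxtimes E$. These two fields are linearly disjoint over $E\boxtimes E$. Hence $\Delta(E)\subset E\boxtimes E$. It follows that $\sigma$ maps $E\boxtimes E$ into itself, and bijectively so since $\sigma^p=1$.

Thus $\Delta$ defines, on a variety with function field $E$, a commutative and associative rational law for which $(x,y)\mapsto(x,x+y)$ is birational. By Weil's theorem on birational group laws \cite{We}, it comes from a smooth connected commutative algebraic group $\sg$ over $k$ with function field $E$. The relation $\sigma^p=1$ says that $p\sg=0$. By Chevalley's theorem, $\sg$ is therefore unipotent. Being nontrivial, it has a surjective homomorphism to the additive group. This is the required $u\in E$.
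\end{proof}

\begin{theorem}\label{quot}
If $F$ is large, every nonzero compact Module $G$ has a quotient isomorphic to $\ul{\F}_p$ or to $\so^\circ/\varpi\so^\circ$, for some $\varpi$.
\end{theorem}
\begin{proof}
Replacing $G$ by $G/p$, we may assume that $pG=0$. Let $\eta$ be the idempotent given by Proposition \ref{kernel} for $K=V=G$.

\smallskip
{\bf Case 1.} \emph{$Q=G/G_\eta$ is nonzero.} Let $a\in G(L)$. For any $i,j:L\to L'$, the elements $i(a)$ and $j(a)$ have the same type, hence the same image in $Q$. So the image of $a$ in $Q(L)$ descends along $\Spc L\to*$. It follows that $Q(L)=Q(F)$ for all $L$. Then $[Q]=Q(F)$, and the continuous bijection $[Q\times Q]\to[Q]\times[Q]$ is a homeomorphism. So $[Q]$ is a nonzero compact topological group killed by $p$. A nonzero continuous character $[Q]\to\F_p$ defines a surjective homomorphism $Q\to\ul{\F}_p$.

\smallskip
{\bf Case 2.} \emph{$G=G_\eta$.} Then $\eta\ne0$; let $u$ be as in Proposition \ref{additive}. Let $a_1,\dots,a_m\in Z_\eta(L)$, and let $c$ be of type $\eta$ and generic over $L$. By Proposition \ref{idem}, each $a_i+\dots+a_m+c$ is again of type $\eta$ and generic over $L$. Hence
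\[
u(a_1+\dots+a_m+c)-u(c)=u(a_1)+\dots+u(a_m).
\]
So the right-hand side depends only on $a_1+\dots+a_m$. By Lemma \ref{T}(2), the section $(a,b)\mapsto u(a)-u(b)$ then descends along $Z_\eta\times Z_\eta\to G$ to a homomorphism $\chi:G\to\so^\circ/\so^{\circ\circ}$, which extends $u$.

We have $\so^\circ/\so^{\circ\circ}=\colim_\varpi\so^\circ/\varpi\so^\circ$, and $G$, $G^2$ are qcqs. So $\chi$ lifts to a homomorphism $G\to\so^\circ/\varpi\so^\circ$. Let $H\subset\so^\circ$ be the preimage of its image. Since $u\notin k$, the compact subgroup $H$ contains an element whose reduction is transcendental over $k$. All such elements have the same type, the Gauss point, so they all lie in $H$. Every element of $\so_L$ is a difference of two of them, over a bigger field. Hence $H=\so^\circ$.
\end{proof}

\section{Pontryagin duality}\label{sec3}
We show here that $\bT$ behaves as an injective cogenerator for compact Modules, and we derive Theorem \ref{dual} from this. The field $F$ is again arbitrary. A \emph{character} is a homomorphism to $\bT$.

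\subsection{Extension of characters}
We have $\so^\circ=\Spc F\langle x^{1/p^\infty}\rangle$. By Lemma \ref{T},
\[
\bT_1((\so^\circ)^r)=(F/\fm)[x_1^{1/p^\infty},\dots,x_r^{1/p^\infty}].
\]
In particular, the characters of $\so^\circ$ are the finite sums
\begin{equation}\label{addpol}
x\mapsto\textstyle\sum_{j\in\Z}c_jx^{p^j},\qquad c_j\in F/\fm .
\end{equation}

\begin{lemma}\label{ext}
Let $Q$ be $\ul{\F}_p$ or $\so^\circ/\varpi\so^\circ$. Every extension $0\to\bT\to P\to Q\to0$ of abelian sheaves splits.
\end{lemma}
\begin{proof}
Since $\bT$ is $p$-divisible, $P[p]$ is an extension of $Q$ by $\bT_1$, and it suffices to split this one. For $Q=\ul{\F}_p$, use $H^1(*,\bT_1)=0$.

For the second case, we first show that an extension of $\so^\circ$ by $\bT_1$ splits if it is killed by $p$. By Lemma \ref{T}(1), it has a section $s$ as a sheaf of sets, with $s(0)=0$. Consider the symmetric cocycle $c(x,y)=s(x)+s(y)-s(x+y)$. After composing with a power of Frobenius, which is an automorphism of $\so^\circ$, we may assume that $c\in(F/\fm)[x,y]$. By Lazard's lemma \cite[Lemme 3]{Laz}, we can modify $s$ so that
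\[
c(x,y)=\sum_{j\ge1}c_j\,\frac{(x+y)^{p^j}-x^{p^j}-y^{p^j}}{p},\qquad c_j\in F/\fm .
\]
Then $0=p\,s(x)=\sum_{i=1}^{p-1}c(ix,x)=-\sum_jc_jx^{p^j}$. So $c=0$, as claimed.

Hence the projection $\so^\circ\to\so^\circ/\varpi\so^\circ$ lifts to a homomorphism $\so^\circ\to P[p]$. Its restriction to $\varpi\so^\circ$ is a character. This character extends to $\so^\circ$, by \eqref{addpol} and the divisibility of the $\so_F$-module $F/\fm$. Subtracting the extension gives a splitting.
\end{proof}

\begin{proposition}\label{exact}
The functor $G\mapsto G^\vee$ is exact on compact Modules and takes values in $\sm$. If $G^\vee=0$, then $G=0$.
\end{proposition}
\begin{proof}
{\bf Step 1.} \emph{The case where $F$ is large.} Let $H\subset G$ be compact Modules and let $\chi\in H^\vee$. Suppose that $\chi$ does not extend to $G$. Consider the compact subgroups $G'$, with $H\subset G'\subset G$, to which $\chi$ does not extend. Their set is stable under intersections of chains, by Lemma \ref{T}(3) applied to the $G'$ and to the $G'\times G'$. So it has a minimal element $G'$, and $G'\ne H$.

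By Theorem \ref{quot}, there is a compact subgroup $G''$, with $H\subset G''\subset G'$, such that $G'/G''$ is $\ul{\F}_p$ or $\so^\circ/\varpi\so^\circ$. The character $\chi$ extends to $G''$ by minimality, and then to $G'$ by Lemma \ref{ext}. This contradiction proves exactness. The last claim follows from Theorem \ref{quot}, since $\ul{\F}_p$ and $\so^\circ/\varpi\so^\circ$ have obvious nonzero maps to $\so^\circ/\so^{\circ\circ}\subset\bT_1$.

\smallskip
{\bf Step 2.} \emph{Base change.} Let $F'$ be a large test field and let $A'=W(\so_{F'})$. Each $A'/p^n$ is faithfully flat over $A/p^n$. So it suffices to show that $G^\vee\otimes_AA'=(G_{F'})^\vee$.

A compact sheaf is the coequalizer of two maps $\Spc R_1\rightrightarrows\Spc R_0$, and $G^\vee$ is the kernel of a map $\bT(G)\to\bT(G^2)$. Thus $G^\vee$ is obtained from modules $\bT(\Spc R)$ by taking kernels, compatibly with base change. By d\'evissage, we are reduced to the equality
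\[
(R/R^{\circ\circ})\otimes_{\so_F}\so_{F'}=R'/R'^{\circ\circ},\qquad R'=R\,\wh\otimes_FF'.
\]
It holds because $R/R^{\circ\circ}=(F/\fm)\otimes_{\so_F}R^\circ$, and $R^\circ\,\wh\otimes_{\so_F}\so_{F'}\to R'^\circ$ is an almost isomorphism \cite[Prop.~6.18 and its proof]{Sch12}.

\smallskip
{\bf Step 3.} \emph{$G^\vee$ lies in $\sm$.} The ideal $\fn$ is an increasing union of free modules, hence flat. So $\sm$ is stable under kernels, cokernels, extensions and filtered colimits of $D$-modules. It contains $R/R^{\circ\circ}=(F/\fm)\otimes_{\so_F}R^\circ$. Hence it contains $\bT(\Spc R)$, and $G^\vee$.
\end{proof}

\subsection{Proof of Theorem \ref{dual}}
We first check biduality on a family of cogenerators.

\smallskip
{\bf Step 1.} \emph{The Modules $G_{n,\varpi}=W_n(\so^\circ)/[\varpi]$.} Consider the map
\[
D\otimes_A\bT_n(*)\to W_n(\so^\circ)^\vee,\qquad \phi^j\otimes t\mapsto\{w\mapsto\phi^j(tw)\}.
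\]
It is an isomorphism: for $n=1$ this is \eqref{addpol}, and the general case follows by d\'evissage from Proposition \ref{exact}. Taking the kernel of precomposition with $[\varpi]$, we get
\[
G_{n,\varpi}^\vee=D\otimes_AP,\qquad P=[\varpi]^{-1}W_n(\fm)/W_n(\fm)\simeq\fn\otimes_AA/(p^n,[\varpi]).
\]
The module $P$ is the increasing union of its cyclic submodules generated by $[\varpi']^{-1}$, for $|\varpi|<|\varpi'|<1$. The annihilator of this generator in $W_n(\so_F)$ is $[\varpi']W_n(\fm)$. The sections of $\bT_n$ killed by this ideal form the subsheaf $[\varpi']^{-1}W_n(\so^\circ)/W_n(\so^{\circ\circ})$. Hence
\[
G_{n,\varpi}^{\vee\vee}=\lim_{\varpi'}W_n(\so^\circ)/[\varpi']W_n(\so^{\circ\circ})=\lim_{\varpi'}W_n(\so^\circ)/[\varpi']W_n(\so^\circ)=G_{n,\varpi}.
\]
The second equality holds because the two systems are interleaved, and the third by exactness of cofiltered limits of compact Modules. Under this identification, the evaluation map $G_{n,\varpi}\to G_{n,\varpi}^{\vee\vee}$ is the identity.

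\smallskip
{\bf Step 2.} \emph{Biduality for $M\in\sm$.} If $m\in M$ is killed by $p^n$ and $[\varpi]$, it defines a $D$-linear map $G_{n,\varpi}^\vee\to M$ whose image contains $\fn m$. As $M=\fn M$, we obtain a presentation
\[
\textstyle\bigoplus_jH_j^\vee\to\bigoplus_iG_i^\vee\to M\to0,
\]
in which all the $G_i$, $H_j$ are of the form $G_{n,\varpi}$. By Step 1,
\[
\textstyle M^\vee=\ker\big(\prod_iG_i\to\prod_jH_j\big).
\]
This is a compact Module. By Lemma \ref{T}(3), a character of $\prod_iG_i$ vanishes on $\prod_{i\notin I}G_i$ for some finite set $I$. So $(\prod_iG_i)^\vee=\bigoplus_iG_i^\vee$, and likewise for the $H_j$. Proposition \ref{exact} now shows that $M\to M^{\vee\vee}$ is an isomorphism.

\smallskip
{\bf Step 3.} \emph{Biduality for compact Modules.} The dual of $G\to G^{\vee\vee}$ is a left inverse of the isomorphism $G^\vee\to G^{\vee\vee\vee}$, so it is an isomorphism. By Proposition \ref{exact}, the kernel and the cokernel of $G\to G^{\vee\vee}$ vanish. \qed

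\section{Locally compact Vector Spaces}\label{sec4}
We now prove Theorem \ref{main}. We construct lattices, treat closed subspaces of Banach--Colmez spaces, and then use duality to embed an arbitrary locally compact Space in a Banach--Colmez space.

\begin{definition}
A Vector Space is \emph{locally compact} if it satisfies condition (4) of Theorem \ref{main}.
\end{definition}

A Vector Space with a lattice $\Lambda$ is partially proper, and each of its quasi-compact subsheaves lies in some $p^{-n}\Lambda$.

\subsection{Review of Banach--Colmez spaces}\label{BC}
For $S\in{\rm Perf}_F$, write $X_{\FF,S}=Y_{\FF,S}/\phi^{\Z}$ and $\B(S)=\so(Y_{\FF,S})$. We use the following results.
\begin{enumerate}
\item[(a)] Banach--Colmez spaces are stable under kernels, cokernels and extensions of Vector Spaces. Each of them is of the form $\bW'/\ul E_2$, where $\bW'$ is an extension of some $\Ga^n$ by $\ul E_1$, and $E_1,E_2$ are finite-dimensional $\Q_p$-vector spaces (\cite{Col}, \cite{LB}; see also \cite[Cor.~3.10]{AnLB}).
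\item[(b)] They are partially proper locally spatial diamonds \cite[Prop.~II.2.16, Prop.~II.3.5]{FS}.
\item[(c)] For $d,h\ge1$, the presheaf
\[
\bW_{d,h}:S\mapsto\B(S)/(p^d-\phi^{-h})\B(S)
\]
is a Banach--Colmez space. Indeed, it is $H^1(X_{\FF,S},\se)$, for $\se$ semistable of rank $h$ and degree $-d$ (\cite[Prop.~II.2.5]{FS}, \cite[Th.~1.2]{LB}).
\end{enumerate}

\subsection{Lattices}

\begin{lemma}\label{sep}
A Vector Space $V$ that is a locally spatial diamond is separated.
\end{lemma}
\begin{proof}
It suffices to show that the zero section is a closed immersion. Let $U\subset V$ be a spatial open subsheaf containing $0$. Let $S\to U$ be a quasi-pro-\'etale surjection, with $S$ strictly totally disconnected. Then $S_0=S\times_U*$ is a quasi-compact perfectoid space, pro-\'etale over $*$. So $|S_0|\subset|S|$ is pro-constructible, and its points have completed residue field $F$. Such a point has no proper specialization in $S$, since $S$ lives over $\Spa(F,\so_F)$. Hence $|S_0|$ is closed.
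\end{proof}

\begin{proposition}\label{lattice}
Let $V$ be a separated Vector Space in which $0$ has a quasi-compact open neighborhood $U$. Then $\ov V$ is locally compact. In particular, Banach--Colmez spaces are locally compact.
\end{proposition}
\begin{proof}
For $S$ quasi-compact, an open subsheaf of $\ul{\Z}_p\times S$ that contains $\{0\}\times S$ contains $p^m\ul{\Z}_p\times S$ for $m\gg0$. So every section of $V$ over an affinoid lies in $p^{-m}U$ for $m\gg0$, and likewise for $\ov V$ and the compact subsheaf $\ov U$. Apply the same remark to the map
\[
\ul{\Z}_p\times U\times U\to V,\qquad(\lambda,a,b)\mapsto\lambda a+b .
\]
We find $n$ such that $U\pm p^nU\subset U$. For every test field $L$, the subgroup $H(L)$ generated by $p^n\ov U(L)$ is therefore contained in $\ov U(L)$.

The types of the elements of all the $H(L)$ form a subset of $[\ov U]$ that is stable under $*$. By separate continuity, so is its closure, which is $[K]$ for a compact $K\subset\ov U$. Proposition \ref{kernel} gives a compact subgroup $\Lambda\subset\ov V$ containing $K$. It contains $p^n\ov U$, so it is a lattice.

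Choose $m$ with $\Lambda\subset p^{-m}\ov U$. The complement of $|p^{n+1}U|$ in $|p^{-m}U|$ is quasi-compact, so its image in $[p^{-m}\ov U]$ is closed. This image does not contain $0$, because $0$ is a closed point of $|V|$. Its complement is thus a neighborhood of $0$ in $[p^{-m}\ov U]$, and it is contained in $[p^{n+1}\ov U]\subset[p\Lambda]$.
\end{proof}

\subsection{Closed subspaces}

\begin{lemma}\label{closed}
Let $V'$ be locally compact. A sub-Vector Space $V\subset V'$ is closed if and only if it is locally compact.
\end{lemma}
\begin{proof}
Let $\Lambda'\subset V'$ be a lattice as in the definition. If $V$ is closed, $\Lambda=V\cap\Lambda'$ is a lattice, and $[p\Lambda]=[\Lambda]\cap[p\Lambda']$ is a neighborhood of $0$ in $[\Lambda]$.

Conversely, let $\Lambda\subset V$ be a lattice as in the definition. The compact groups $\Lambda\cap p^n\Lambda'$ have zero intersection, so one of them lies in $p\Lambda$. For this $n$, let $v$ be a section of $V\cap p^n\Lambda'$ that lies in $p^{-m}\Lambda$, with $m\ge1$. Then $p^mv\in\Lambda\cap p^n\Lambda'\subset p\Lambda$, so $v$ lies in $p^{-m+1}\Lambda$. Hence $V\cap p^n\Lambda'=\Lambda\cap p^n\Lambda'$ is compact. By scaling, so is $V\cap p^j\Lambda'$ for all $j\in\Z$. Thus $V$ is closed.
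\end{proof}

\begin{proposition}\label{cartan}
A locally compact Vector Space $V$ that embeds in a Banach--Colmez space $\bW$ is a Banach--Colmez space.
\end{proposition}
\begin{proof}
Assume first that $\bW=\Ga$, and let $\Lambda\subset V$ be a lattice as in the definition. Suppose that some $a\in\Lambda(L)\subset L^\sharp$ is not in $C$, and let $r>0$ be its distance to $C$. If $b$ lies in an extension of $L^\sharp$ and $|b|<r$, then $|a+b-c|=|a-c|$ for all $c\in C$. So $a+b$ has the same type as $a$, and $b$ lies in $\Lambda$. Thus $\Lambda$ contains a disc, and $V=\Ga$.

Otherwise $E=[\Lambda]$ is a compact $\Z_p$-submodule of $C$, and $\Lambda=\ul E$. As $pE$ is open in $E$, the quotient $E/p$ is finite. So $E$ is finitely generated, and $V\simeq\ul{\Q}_p^{\,s}$ for some $s$.

In general, $V$ is closed in $\bW$ by Lemma \ref{closed}. By \S\ref{BC}(a), we may replace $\bW$ by $\bW'$ and $V$ by its preimage. So we may assume that $\bW$ has a finite filtration $0\subset\bW_1\subset\cdots$ with graded pieces $\Ga$ or $\ul{\Q}_p$. We argue by induction on its length. The Space $V_1=V\cap\bW_1$ is locally compact and embeds in $\Ga$, so it is a Banach--Colmez space. Then $V/V_1$ is closed in the Banach--Colmez space $\bW/V_1$, so it is locally compact. It embeds in $\bW/\bW_1$, so it is a Banach--Colmez space by induction. Hence so is $V$.
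\end{proof}

\subsection{The embedding theorem}
Set $\wh\bT=\lim_n\bT_n$, the limit being taken along the reduction maps. Its value on $\Spa(R,R^+)$ is $W(R)/W(R^{\circ\circ})$. For $d,h\geq1$ and $\varpi$, set
\[
\nabla=p^d-[\varpi]\phi^{-h}\in D,\qquad \bK=\ker(\nabla:\wh\bT\to\wh\bT).
\]

\subsubsection{Solving a Frobenius equation}

\begin{proposition}\label{solve}
Let $\Lambda$ be a compact Module without $p$-torsion, such that $[p\Lambda]$ is a neighborhood of $0$ in $[\Lambda]$. For suitable $d,h,\varpi$ and $r$, there is an injective homomorphism $\Lambda\to\bK^r$.
\end{proposition}
\begin{proof}
{\bf Step 1.} \emph{Finite generation.} Let $M=\Lambda^\vee$. For a finitely generated $D$-submodule $M_0\subset M$, we have $\fn M_0=\fn\otimes_AM_0\in\sm$, because $\fn$ is flat and $\fn^2=\fn$. The union of the $\fn M_0$ is $M$. By Theorem \ref{dual}, the kernels of the surjections $\Lambda\to(\fn M_0)^\vee$ form a filtered family of compact subgroups with zero intersection. So one of them lies in $p\Lambda$. Dually,
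\[
M[p]=(\Lambda/p)^\vee\subset\fn M_0\subset M_0 .
\]
Fix such an $M_0$, and $d\ge1$ with $p^dM_0=0$.

Set $\wh M=\Hom(\Lambda,\wh\bT)=\lim_nM[p^n]$. By Proposition \ref{exact}, $M$ is $p$-divisible. Hence $\wh M$ is $p$-adically complete and $p$-torsion free, and $\wh M/p^n=M[p^n]$. Lift generators of $M_0\subset M[p^d]$ to $\chi_1,\dots,\chi_r\in\wh M$, and set
\[
N=\textstyle\sum_iD\chi_i+p^d\wh M .
\]
The inclusion $M[p]\subset M_0$ says that $p^{d-1}\wh M\subset N$. So $N$ is $p$-adically complete, and
\begin{equation}\label{small}
p^d\wh M\subset pN .
\end{equation}

\smallskip
{\bf Step 2.} \emph{Choice of $\varpi$ and $h$.} Since $M[p^d]=\fn M[p^d]$, there is $\varpi$ such that $\chi_i\in[\varpi]\wh M+p^d\wh M$ for all $i$. Since every element of $M[p^{2d}]$ is killed by a power of $[\varpi]$, there is $h\ge1$ such that $[\varpi]^{p^h}\chi_i\in p^{2d}\wh M$ for all $i$. Consider the continuous operator
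\[
\Psi=p^{-d}[\varpi]\phi^{-h}
\]
on $\wh M[1/p]$, so that $\nabla=p^d(1-\Psi)$. Set $N^-=\sum_i\sum_{j\le0}A\phi^j\chi_i$ and $N^+=\sum_i\sum_{j\ge0}A\phi^j\chi_i$. We claim that
\begin{equation}\label{pm}
\Psi(N^-)\subset p^d\wh M,\qquad N^+\subset\Psi(p^d\wh M)+p^d\wh M .
\end{equation}
For $j\le0$ we have $[\varpi]^{p^h}\phi^j\chi_i=\phi^j([\varpi]^{p^{h-j}}\chi_i)\in p^{2d}\wh M$. As $\Psi=p^{-d}\phi^{-h}[\varpi]^{p^h}$, this gives the first inclusion. For $j\ge0$ we have $\phi^j\chi_i\in[\varpi]^{p^j}\wh M+p^d\wh M$. As $\Psi(p^d\wh M)=[\varpi]\wh M$, this gives the second.

\smallskip
{\bf Step 3.} \emph{We have $N\subset(1-\Psi)N$.} Let $y\in N$. Modulo $p^d\wh M$, write $y\equiv y^-+y^+$ with $y^\pm\in N^\pm$, and $y^+\equiv\Psi z$ with $z\in p^d\wh M$. By \eqref{pm},
\[
(1-\Psi)(y^--z)=y^--\Psi y^--z+\Psi z\equiv y\pmod{p^d\wh M}.
\]
By \eqref{small}, this shows that $N\subset(1-\Psi)N+pN$. The claim follows by successive approximation.

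\smallskip
{\bf Step 4.} \emph{Correction of the generators.} Each $\chi_i$ lies in $N^-\cap N^+$. So $\Psi\chi_i\in p^d\wh M$, and $\chi_i\equiv\Psi z_i$ modulo $p^d\wh M$ for some $z_i\in p^d\wh M$. Then
\[
(1-\Psi)(\chi_i+z_i)\in p^d\wh M\subset pN .
\]
By Step 3, this element equals $(1-\Psi)x_i$ for some $x_i\in pN$. Set $\theta_i=\chi_i+z_i-x_i$. Then $\nabla\theta_i=0$, so $\theta_i$ maps $\Lambda$ to $\bK$.

Moreover $\theta_i\equiv\chi_i$ modulo $pN$. By \eqref{small}, it follows that $N=\sum_iD\theta_i+p^nN$ for $n=1$, hence for all $n$. As $\wh\bT$ is $p$-adically separated, a section of $\Lambda$ killed by all the $\theta_i$ is killed by $N$. As $\wh\bT$ has no $p$-torsion, it is killed by $\wh M$, hence by $M$. So it is zero, by Theorem \ref{dual}.
\end{proof}

\subsubsection{Passage to the Fargues--Fontaine curve}

\begin{lemma}\label{curve}
There is a homomorphism $\beta:\bK\to\bW_{d,h}$ that is injective on test fields.
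\end{lemma}
\begin{proof}
Set $q=p^h$. Choose $\alpha\in\fm$ with $\alpha/\alpha^{1/q}=\varpi$, so that
\[
[\alpha]^{-1}\nabla=(p^d-\phi^{-h})[\alpha]^{-1}.
\]
A section $t$ of $\bK$ over $S=\Spa(R,R^+)$ is the class of some $w\in W(R)$ with $\nabla w\in W(R^{\circ\circ})\subset\B(S)$. Let $\beta(t)$ be the class of $[\alpha]^{-1}\nabla w$. By the displayed formula, it does not depend on the choice of $w$.

Let now $R=L$ be a test field, with valuation $v$, and assume that $\beta(t)=0$. So
\begin{equation}\label{eq}
[\alpha]^{-1}\nabla w=p^dg-\phi^{-h}g,\qquad g\in\B(L).
\end{equation}
Recall from \cite[\S\S1.4--1.6, 1.10]{FF} that $\B(L)$ carries valuations $v_s$, for $s>0$, extending
\[
\textstyle v_s(\sum_np^n[x_n])=\inf_n(v(x_n)+ns).
\]
They are continuous in $s$ and satisfy $v_{ps}\circ\phi=p\,v_s$. An element lies in $W(\so_L)$ if and only if all its valuations $v_s$ are $\geq0$.

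We claim that $p^m[\alpha]g\in W(\so_L)$ for some $m$. We may assume $g\neq0$. Set $a=v(\alpha)>0$ and $\lambda(s)=v_s(g)/s$. The left-hand side of \eqref{eq} has $v_s\geq-a$. Hence
\[
\lambda(qs)\ge\min(\lambda(s)+d,\,-a/s),\qquad \lambda(s)+d\ge\min(\lambda(qs),\,-a/s).
\]
Choose $s_0$ such that $a/s-a/(qs)\ge d$ for $s\le s_0$. Choose an integer $m\ge\max(d,a/s_0)$ such that $\lambda\ge-m$ on $[s_0,qs_0]$. By induction, the first inequality gives $\lambda\ge-m$ on $[s_0,\infty)$. If $s\le s_0$ and $\lambda(qs)\ge-m-a/(qs)$, the second gives $\lambda(s)\ge-m-a/s$. So this last bound holds for all $s>0$, which is the claim.

Set $w'=p^m[\alpha]g\in W(\so_L)$. By \eqref{eq}, $\nabla w'=p^m\nabla w$. The operator $\nabla$ is injective on $W(L)$, being injective modulo $p$. So $p^mw=w'$, and $w\in W(\so_L)$. Then $p^dw=\nabla w+[\varpi]\phi^{-h}w$ lies in $W(L^{\circ\circ})$. Hence so does $w$, and $t=0$.
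\end{proof}

\subsection{Proofs of the main results}
\subsubsection{Proof of Theorem \ref{main}}
The implication (1)$\Rightarrow$(2) is \S\ref{BC}(b), and (2)$\Rightarrow$(3) follows from Lemma \ref{sep}.

\smallskip
(4)$\Rightarrow$(1). By Lemma \ref{contr}, the lattice $\Lambda$ is a compact Module. Proposition \ref{solve} and Lemma \ref{curve} give a homomorphism $\Lambda\to\bW_{d,h}^r$ that is injective on test fields. It factors through a lattice of $\bW_{d,h}^r$. Being a map of compact Modules, it is $\ul{\Z}_p$-linear and injective. Inverting $p$, we get an embedding of Vector Spaces $V\to\bW_{d,h}^r$. We conclude by Proposition \ref{cartan}.

\smallskip
(3)$\Rightarrow$(4). By Proposition \ref{lattice}, $\ov V$ satisfies (4). It remains to show that $V=\ov V$. These sheaves have the same sections over affinoids of the form $\Spa(R,R^\circ)$, so it suffices to cover $\ov V$ by such affinoids.

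We have just seen that $\ov V$ is a Banach--Colmez space. So it is a quotient of an extension $\bW'$ of $\Ga^n$ by $\ul E_1$. Let $E_0\subset E_1$ be a $\Z_p$-lattice. The sheaf $\bW'/\ul E_0$ is separated and \'etale over $\Ga^n$, hence comes from a smooth rigid analytic variety over $C$ \cite[Lemmas 10.13, 15.6]{SchD}. The tower $\bW'=\lim_m\bW'/p^m\ul E_0$ is an object of the pro-\'etale site of this variety. By \cite[Prop.~4.8]{Sch13}, it is covered by affinoid perfectoid objects $\lim_i\Spa(R_i,R_i^\circ)$ with finite \'etale surjective transition maps. These maps are isometric for the spectral norms. So the completion of $\colim_iR_i^\circ$ is the whole ring of power-bounded elements of the limit, and the same holds after tilting. \qed

\subsubsection{Proof of Corollary \ref{cor}}
Claim (1) follows from Proposition \ref{lattice}, Lemma \ref{closed} and Proposition \ref{cartan}.

For (2), recall from \cite[Th.~1.2]{LB} that perfect complexes on $X_{\FF}$ carry a bounded $t$-structure for which $\R\tau'_*$ is $t$-exact and identifies the heart with the category of Banach--Colmez spaces. Since $\R\tau'_*$ is fully faithful (\cite[Cor.~3.10]{AnLB}, \cite[Th.~1.1]{TVS}), its essential image is stable under cones. This image therefore consists of the bounded complexes whose cohomology sheaves are Banach--Colmez spaces. Now apply Theorem \ref{main}. The last assertion follows from the identity $\R\tau_*=\R\pi_*\R\tau'_*$ of \cite[Th.~1.1]{TVS}. \qed

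\begin{thebibliography}{99}

\bibitem{AnLB} J.~Ansch\"utz, A.-C.~Le Bras,
{\em A Fourier transform for Banach--Colmez spaces.}
J. Eur. Math. Soc. 27 (2025), 3651--3712.

\bibitem{ALBM} J.~Ansch\"utz, A.-C.~Le Bras, L.~Mann,
{\em A 6-functor formalism for solid quasi-coherent sheaves on the Fargues--Fontaine curve.}
arXiv:2412.20968.

\bibitem{Ber} V.~G.~Berkovich,
{\em Spectral theory and analytic geometry over non-Archimedean fields.}
Math. Surveys and Monographs 33, Amer. Math. Soc., 1990.

\bibitem{CGK} A.~Chernikov, K.~Gannon, K.~Krupi\'nski,
{\em Definable convolution and idempotent Keisler measures III. Generic stability, generic transitivity, and revised Newelski's conjecture.}
arXiv:2406.00912.

\bibitem{Col} P.~Colmez,
{\em Espaces de Banach de dimension finie.}
J. Inst. Math. Jussieu 1 (2002), 331--439.

\bibitem{CGLN} P.~Colmez, S.~Gilles, Z.~Li, W.~Nizio\l,
{\em $C_{\rm st}$-conjecture for compactly supported pro-\'etale cohomology.}
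arXiv:2611.11589.

\bibitem{TVS} P.~Colmez, W.~Nizio\l,
{\em Topological Vector Spaces.}
arXiv preprint, 2025.

\bibitem{Far} L.~Fargues,
{\em Groupes analytiques rigides $p$-divisibles.}
Math. Ann. 374 (2019), 723--791; part II, arXiv:1901.08272.

\bibitem{FF} L.~Fargues, J.-M.~Fontaine,
{\em Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique.}
Ast\'erisque 406 (2018).

\bibitem{FS} L.~Fargues, P.~Scholze,
{\em Geometrization of the local Langlands correspondence.}
Ast\'erisque 466 (2026), 1--434.

\bibitem{Ger} L.~Gerth,
{\em A Dieudonn\'e theory for analytic $p$-divisible groups and applications to Shimura varieties.}
arXiv:2602.05764.

\bibitem{HHM} D.~Haskell, E.~Hrushovski, D.~Macpherson,
{\em Stable domination and independence in algebraically closed valued fields.}
Lecture Notes in Logic 30, Cambridge University Press, 2008.

\bibitem{HR} E.~Hrushovski, S.~Rideau-Kikuchi,
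{\em Valued fields, metastable groups.}
Selecta Math. 25 (2019), no.~47.

\bibitem{Laz} M.~Lazard,
{\em Sur les groupes de Lie formels \`a un param\`etre.}
Bull. Soc. Math. France 83 (1955), 251--274.

\bibitem{LB} A.-C.~Le Bras,
{\em Espaces de Banach--Colmez et faisceaux coh\'erents sur la courbe de Fargues--Fontaine.}
Duke Math. J. 167 (2018), 3455--3532.

\bibitem{Plu} J.~Pl\^ut,
{\em Analytic $p$-adic Banach spaces and the fundamental lemma of Colmez and Fontaine.}
arXiv:1610.09821.

\bibitem{Poi} J.~Poineau,
{\em Les espaces de Berkovich sont ang\'eliques.}
Bull. Soc. Math. France 141 (2013), 267--297.

\bibitem{Sch12} P.~Scholze,
{\em Perfectoid spaces.}
Publ. Math. Inst. Hautes \'Etudes Sci. 116 (2012), 245--313.

\bibitem{Sch13} P.~Scholze,
{\em $p$-adic Hodge theory for rigid-analytic varieties.}
Forum Math. Pi 1 (2013), e1.

\bibitem{SchD} P.~Scholze,
{\em \'Etale cohomology of diamonds.}
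Ast\'erisque 466 (2026), 439--672.

\bibitem{We} A.~Weil,
{\em On algebraic groups of transformations.}
Amer. J. Math. 77 (1955), 355--391.

\end{thebibliography}
\end{document}
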